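\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}\newcommand{\LL}{\mathbb L}
\newcommand{\ps}[1]{[\![#1]\!]}\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathrm c}\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Diag}{Diag}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
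\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{conj}[defi]{Conjecture}

\begin{document}
\title{Christol's conjecture and\\ the generalized Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Christol conjectured that every globally bounded D-finite power series is the
diagonal of a rational function. We prove that the generalized Hodge conjecture
implies this for all hypergeometric functions, with arbitrary parameters. Only
one of its consequences is needed, Grothendieck's effectivity conjecture. For
reduced hypergeometric functions we show that being a diagonal is equivalent to
an explicit instance of the latter. In the opposite direction, we prove that
Christol's conjecture implies the effectivity conjecture for the primitive
cohomology of every smooth projective hypersurface over $\Qb$.
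\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{diagonal} of a power series
$R=\sum r_{i_0,\dots,i_n}x_0^{i_0}\cdots x_n^{i_n}$ is
$\Diag(R)=\sum_i r_{i,\dots,i}\,t^i$. We say that $f\in\C\ps t$ \emph{is a
diagonal} if $f=\Diag(R)$ for a rational function $R$, in any number of
variables, which is regular at the origin. If $f\in\Q\ps t$ is a diagonal, then
$R$ can be chosen over $\Q$, and $f$ has two classical properties. It is
\emph{D-finite}, that is, it satisfies a linear differential equation over
$\Q(t)$. It is also \emph{globally bounded}: its radius of convergence is
positive and $f(Ct)-f(0)\in\Z\ps t$ for some integer $C\geq1$.

\begin{conj}[Christol \cite{Chr86,Chr90}]\label{conj:C}
Every globally bounded D-finite series $f\in\Q\ps t$ is a diagonal.
\end{conj}

The standard test case consists of the \emph{hypergeometric functions}
\begin{equation}\label{eq:F}
F(t)=\sum_{n\ge0}\frac{(a_1)_n\cdots(a_r)_n}{(b_1)_n\cdots(b_r)_n}\,t^n\in\Q\ps t,
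\qquad a_i,b_j\in\C\setminus(-\N),
\end{equation}
where $(a)_n=a(a+1)\cdots(a+n-1)$ and $0\in\N$. Every non-polynomial globally
bounded ${}_pF_q$ has this form. So does, after rescaling $t$, the generating
function of every balanced integral factorial ratio. Global boundedness of
\eqref{eq:F} is decided by a finite criterion of Christol. Algebraicity is
decided by the interlacing criterion of Beukers and Heckman \cite{BH89}, which
F\"urnsinn and Yurkevich \cite{FY24} extended to arbitrary parameters. The
diagonals lie between these two classes, and we study the remaining question:

\begin{quote}
\emph{When is a globally bounded hypergeometric function a diagonal?}
\end{quote}

The answer is expressed in terms of Hodge structures. For example,
\begin{equation}\label{eq:intro}
{}_4F_3\bigl([\tfrac1{11},\tfrac2{11},\tfrac3{11},\tfrac7{11}],[\tfrac12,1,1];t\bigr)
\end{equation}
is globally bounded, and it determines a family of Hodge structures of weight
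two. These are known to occur, after a Tate twist, in the cohomology of
varieties of large dimension. We show that \eqref{eq:intro} is a diagonal if and
only if they occur in the cohomology of \emph{surfaces}. That they do is
predicted by the generalized Hodge conjecture.

Theorem~\ref{thm:hyp} establishes such an equivalence for all reduced
hypergeometric functions. It also shows that \emph{the generalized Hodge
conjecture implies Conjecture~\ref{conj:C} for every hypergeometric function},
including those with irrational parameters or with integral differences between
parameters.

Theorem~\ref{thm:X} goes the other way. Let $X$ be a smooth hypersurface of
dimension $n$ and degree $d$ over $\Qb$, and let $j=\lfloor(n+1)/d\rfloor$ be
its Hodge coniveau. Then \emph{Conjecture~\ref{conj:C} implies that
$H^n_\prim(X,\Q)(j)$ occurs in the cohomology of a variety of dimension $n-2j$}.
Together with the usual Hodge conjecture, it therefore implies that
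$H^n_\prim(X,\Q)$ is supported in codimension $j$. This case of the generalized
Hodge conjecture is open already for $j=2$ \cite{Voi10}.

We do not prove Conjecture~\ref{conj:C} itself, even for all hypergeometric
functions. The equivalence and the two implications are unconditional, and they
identify what a proof or a counterexample has to achieve.

Section~\ref{sec:history} reviews earlier work and Section~\ref{sec:result}
states the results. The proofs occupy
Sections~\ref{sec:crit}--\ref{sec:X}, and Section~\ref{sec:ex} contains
examples.

\section{Previous work}\label{sec:history}

Algebraic series are diagonals by a theorem of Furstenberg \cite{Fur67}, and
diagonals are stable under Hadamard products. In this way Christol
\cite{Chr86,Chr90} treated the functions \eqref{eq:F} whose lower parameters
are all integers. Abdelaziz, Koutschan and Maillard \cite{AKM20} and Bostan and
Yurkevich \cite{BY22} found further families of hypergeometric diagonals through
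explicit identities. The survey \cite{Lit26} places the conjecture among the
open problems on G-functions.

The connection between diagonals and integrals over vanishing tori is due to
Deligne \cite{Del84} and Christol \cite{Chr85}; see also \cite{And89}. Harder and
Kramer-Miller \cite{HKM25} used it to bound the number of variables from below.

We recall the arithmetic facts that we need. Following \cite{FY24}, the function
\eqref{eq:F} is \emph{contracted} if $a_i-b_j\notin\N$ for all $i,j$, and
\emph{reduced} if $a_i-b_j\notin\Z$ for all $i,j$. Its \emph{contraction}
$F^\cc$ is obtained by repeatedly deleting a pair $(a_i,b_j)$ with
$a_i-b_j\in\N$ as small as possible. Put $\theta=t\,\mathrm d/\mathrm dt$. The
proofs of \cite[Lemma~4.4, Corollary~4.5]{FY24} show that
\begin{equation}\label{eq:contr}
F\in\Qb[\theta]\,F^\cc\qquad\text{and}\qquad F^\cc\in\Qb(t)[\theta]\,F.
\end{equation}
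Suppose that $F$ is globally bounded. Then it is a G-function, so $F^\cc$ has
rational parameters by Galo\v ckin's theorem \cite{Gal81} (see
\cite[\S2]{FY24}). By \eqref{eq:contr}, $F^\cc$ is globally bounded as well.

For $x\in\R$ let $\fr x\in(0,1]$ be its representative modulo $\Z$. For
contracted functions, Christol's criterion \cite[Prop.~1]{Chr86} reads as
follows.

\begin{thm}[Christol]\label{thm:christol}
Let $F$ be contracted, with rational parameters of common denominator $D_0$.
Then $F$ is globally bounded if and only if
\begin{equation}\label{eq:christol}
\#\{i:\fr{\lambda a_i}<\xi\}\ \ge\ \#\{j:\fr{\lambda b_j}\le\xi\}
\end{equation}
for all $\xi\in(0,1]$ and all integers $\lambda$ prime to $D_0$.
\end{thm}

In this situation no $a_i$ is an integer (take $\xi=1$). The number $h$ of
integers among the $b_j$ is the \emph{height} of $F$. For $x\in(0,1)\setminus\Q$
put
\begin{equation}\label{eq:Z1}
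Z_\lambda(x)=\#\{i:\fr{\lambda a_i}<x\}-\#\{j:\fr{\lambda b_j}<x\}.
\end{equation}
Then $Z_\lambda\ge0$ and $Z_\lambda(x)+Z_{-\lambda}(1-x)=h$, hence
$0\le Z_\lambda\le h$. If $r\ge1$, then $Z_\lambda$ is positive just after the
smallest $\fr{\lambda a_i}$, so $h\ge1$.

The same step functions govern Hodge numbers. Fedorov \cite{Fed18} proved this
for irreducible hypergeometric equations, and Rodriguez Villegas \cite{RV19}
interpreted the integrality of a factorial ratio as the vanishing of certain
Hodge numbers. His interpretation is the closest precursor of
Section~\ref{sec:hyp}.

We turn to Hodge theory. All pure Hodge structures are rational and polarizable.
A Hodge structure $V$ of weight $w$ is
\begin{itemize}
\item \emph{effective} if $V^{p,q}=0$ unless $p,q\ge0$;
\item \emph{geometric} if it embeds in $H^w(Y,\Q)$ for a smooth projective
complex variety $Y$, not necessarily connected;
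\item \emph{motivic} if some Tate twist of $V$ is geometric.
\end{itemize}
In the second definition one can take $Y$ of pure dimension $w$, by the weak
Lefschetz theorem or by multiplying with a projective space. Geometric Hodge
structures are stable under subquotients, tensor products, and direct sums in a
given weight. Motivic ones are in addition stable under duals.

\begin{conj}[Effectivity conjecture, Grothendieck \cite{Gro69}]\label{conj:E}
Every effective motivic Hodge structure is geometric.
\end{conj}

The generalized Hodge conjecture says that if $V$ is effective and
$V(-j)\subseteq H^{w+2j}(X,\Q)$, then $V(-j)$ is supported on a closed subset
$Z$ of codimension $j$. In that case $V$ is a subquotient of $H^w$ of a
resolution of $Z$, so Conjecture~\ref{conj:E} follows. The latter is known for
Hodge structures of CM type \cite{Abd05}, and a proof of the generalized Hodge
conjecture for CM abelian varieties appears in the preprint \cite{OAI26}. The
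Hodge structures below are in general not of CM type, and we use neither result.

For hypersurfaces of Hodge coniveau at least two, both conjectures are, to our
knowledge, open in general. The generalized Hodge conjecture is known when the
dimension is much larger than the degree, and for certain sums of forms in
disjoint sets of variables; see the introduction of \cite{Voi10}.

\section{The diagonality criterion}\label{sec:result}

Let $S$ be a non-empty Zariski open subset of $\C\setminus\{0\}$. By a
\emph{variation} we mean a polarizable variation of rational Hodge structure
whose monodromy preserves a lattice. It is \emph{isotypic} if it is a direct sum
of copies of one irreducible variation. For a variation $\VV$ on $S$ we write
$\psi\VV$ for the limit mixed Hodge structure at $t=0$, and $N$ for the
logarithm of the unipotent part of the local monodromy there. A \emph{period} of
$\VV$ is a function $\fr{\gamma,\omega}$, where $\gamma$ is a flat multivalued
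section of $\VV_\C^\vee$ and $\omega$ is a rational section of the algebraic
vector bundle with regular connection attached to $\VV_\C$.

If $\VV$ is effective of weight $w$, then the Hodge types of $\psi\VV$ lie in
$[0,w]^2$ \cite{Sch73}. Consequently
\begin{equation}\label{eq:top}
N^{w+1}=0,\qquad \ker N^w=W_{2w-1}\psi\VV,\qquad
N^w\bigl((\psi\VV)^\vee\bigr)=W_{-2w}\bigl((\psi\VV)^\vee\bigr),
\end{equation}
and the last space is a sum of copies of $\Q(w)$.

\begin{defi}
Let $\VV$ be effective of weight $w$. A series $f\in\C\ps t$ is an
\emph{extremal period} of $\VV$ if $f=\fr{\gamma,\omega}$ with $\gamma$ in the
image of $N^w$.
\end{defi}

\begin{thm}\label{thm:crit}
Let $f\ne0$ be an extremal period of an effective variation $\VV$ on $S$.
\begin{enumerate}[(a)]
\item If uncountably many fibres of $\VV$ are geometric, then $f$ is a diagonal.
\item If $f$ is a diagonal and $\VV$ is isotypic, then all fibres of $\VV$ are
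geometric.
\end{enumerate}
\end{thm}

Our two main results come from recognizing globally bounded series as extremal
periods.

\begin{thm}\label{thm:hyp}
Let $F\in\Q\ps t$ be a globally bounded hypergeometric function with arbitrary
parameters.
\begin{enumerate}[(a)]
\item If Conjecture~\ref{conj:E} holds, in particular if the generalized Hodge
conjecture holds, then $F$ is a diagonal.
\item Suppose that $F$ is transcendental and that $F^\cc$ is reduced, of height
$h$. The variation $\VV_F$ constructed in Proposition~\ref{prop:hyp} is
effective of weight $h-1$ and has motivic fibres. The function $F$ is a diagonal
if and only if these fibres are geometric.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:X}
Assume Conjecture~\ref{conj:C}. Let $X\subset\PP^{n+1}$ be a smooth hypersurface
of dimension $n\ge1$ and degree $d\ge3$ defined over $\Qb$, and put
$j=\lfloor(n+1)/d\rfloor$. Then $H^n_\prim(X,\Q)(j)$ embeds in
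$H^{n-2j}(Y,\Q)$ for a smooth projective variety $Y$ of dimension $n-2j$. If
moreover the Hodge conjecture holds for $X\times Y$, then $H^n_\prim(X,\Q)$ is
supported on a closed subset of codimension $j$.
\end{thm}

We record two further consequences. The first is unconditional.

\begin{cor}\label{cor:conj}
Let $F$ be reduced, transcendental and globally bounded, and let $\lambda$ be
prime to the denominators of its parameters. Let $\widetilde F$ be a
hypergeometric function whose upper and lower parameters are congruent modulo
$\Z$ to the $\lambda a_i$ and the $\lambda b_j$. If $F$ is a diagonal, then so
is $\widetilde F$.
\end{cor}

The second applies to points of maximally unipotent monodromy, for instance those
of Calabi--Yau operators of geometric origin.

\begin{cor}\label{cor:mum}
Assume Conjecture~\ref{conj:E}. Let $\pi$ be a smooth projective family over
$S$, and let $\LL\subseteq R^k\pi_*\C$ be an irreducible local system of rank
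$w+1$ on which $N^w\ne0$. Then every period of $\LL$ which lies in $\C\ps t$ is
a diagonal.
\end{cor}

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

We give the argument first and prove the auxiliary statements afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $w$ be the weight of $\VV$.

(a) By Lemma~\ref{lem:spread}, the pull-back of $\VV$ to some curve $S'$ is a
direct summand of $R^w\pi_*\Q$, for a smooth projective family $\pi$ of relative
dimension $w$. Choose a point $o$ above $t=0$ on the smooth completion of $S'$.
After a finite base change, the family has a semistable model at $o$. After a
further base change, \'etale at $o$, we have $t=s^e$ for a local parameter $s$.
These operations multiply $N$ by a positive integer. Morphisms of local systems
respect the algebraic structures of regular connections, so $f(s^e)$ is a period
of the kind considered in Lemma~\ref{lem:tori}. Hence $s^mf(s^e)$ is a diagonal
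for some $m$, and $f$ is a diagonal by Lemma~\ref{lem:closure}(ii).

(b) By Proposition~\ref{prop:converse}, all but finitely many fibres of $\VV$
are geometric. By Lemma~\ref{lem:spread}, all of them are.
\end{proof}

\begin{lem}\label{lem:closure}
\begin{enumerate}[(i)]
\item If $g\in\C\ps{x_0,\dots,x_n}$ is algebraic, then $\Diag(g)$ is a diagonal.
\item The diagonals form a $\C$-algebra which is stable under $\theta$. If $R$
is a rational power series and $u,v\in\N^{n+1}$, then
$\sum_k([x^{ku+v}]R)\,t^k$ is a diagonal.
\item If a diagonal has its coefficients in a subfield $K\subseteq\C$, then it
is the diagonal of a rational function over $K$.
\item Let $\varphi\in\Q\ps{t,y}$ and let $y_0\in\C$ be transcendental. If
$\varphi(t,y_0t)$ is a diagonal, then so is $\varphi(t,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \cite[Thm.~6.2]{DL87}. Part (ii) follows from the
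description of diagonals as the generating functions of binomial sums
\cite[\S3]{BLS17}.

(iii) Write $R=P/Q$ with $Q(0)=1$. The coefficients of $P$ and $Q$ generate a
$K$-algebra of finite type. Reducing modulo a maximal ideal, we may assume that
they lie in a finite extension of $K$. Now take the average of the conjugates of
$R$ over $K$.

(iv) By (iii), $\varphi(t,yt)=\Diag(P/Q)$ with $P,Q\in\Q(y)[x_0,\dots,x_n]$ and
$Q(0)=1$. For large $m$, the function $y^m(P/Q)(y^mx_0,\dots,y^mx_n)$ is a
rational power series in $x_0,\dots,x_n,y$. Its coefficient of
$(x_0\cdots x_n)^ky^{m(n+1)k+m}$ is $[t^k]\varphi(t,0)$. Apply (ii).
\end{proof}

\begin{lem}\label{lem:spread}
Let $\VV$ be a variation of weight $w$ on $S$ with uncountably many geometric
fibres. There are a smooth curve $S'$ dominating $S$ and a smooth projective
family $\pi\colon\mathcal Y\to S'$ of relative dimension $w$ such that
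$\VV|_{S'}$ is a direct summand of $R^w\pi_*\Q$. Moreover, every fibre of $\VV$
is geometric.
\end{lem}

\begin{proof}
The smooth projective varieties of pure dimension $w$ are the fibres of
countably many smooth projective families $\pi_B$ over smooth bases $B$. Consider
the variation $\Hom(\VV,R^w\pi_{B*}\Q)$ on $S\times B$. By the theorem of
Cattani, Deligne and Kaplan \cite{CDK95}, its integral Hodge classes form a
countable union of algebraic varieties finite over $S\times B$. Along each of
these varieties the class is flat, so its rank as a linear map is locally
constant. By countability, one of them consists of injective maps and dominates
$S$. Let $S'$ be the normalization of a curve in it which dominates $S$. The
resulting embedding of variations splits by polarizability.

Let $t_0\in S$, and take a semistable model at a point above $t_0$. Write
$Y^{(i)}$ for the disjoint union of the $i$-fold intersections of components of
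its special fibre. The limit of $\VV$ at this point is the pure Hodge structure
$\VV_{t_0}$, which is therefore a summand of $\gr^W_wH^w_{\lim}$. By Steenbrink's
spectral sequence \cite{Ste76}, this is a subquotient of
$\bigoplus_{i\ge0}H^{w-2i}(Y^{(2i+1)})(-i)$, which is geometric.
\end{proof}

The next lemma is essentially due to Christol \cite{Chr85}.

\begin{lem}\label{lem:tori}
Let $\mathcal Y$ be a projective family of relative dimension $w$ over a smooth
curve, semistable at a point with local parameter $s$. Let $\omega$ be a
rational section of its $w$-th de Rham bundle, and let
$\gamma\in N^wH_w(Y_s,\C)$. Then $s^m\int_\gamma\omega$ is a diagonal in $s$ for
large $m$.
\end{lem}

\begin{proof}
At each point $P$ where $w+1$ components of the special fibre meet, choose local
parameters $x_0,\dots,x_w\in\mathcal O_{\mathcal Y,P}$ with $s=x_0\cdots x_w$.
Let $T_P\subset Y_s$ be the torus $|x_1|=\dots=|x_w|=\varepsilon$. Integration
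over the $T_P$ gives the edge map
$H^w_{\lim}\to\gr^W_{2w}H^w_{\lim}\hookrightarrow\bigoplus_P\Q(-w)$ of
Steenbrink's spectral sequence. Its kernel is $\ker N^w$ by \eqref{eq:top}.
Hence $\gamma$ is a linear combination of the $T_P$.

On the generic fibre of an affine neighbourhood of $P$, the class $\omega$ is
represented by a regular $w$-form. We can write this form as
$s^{-m}g\,\frac{\mathrm dx_1}{x_1}\wedge\dots\wedge\frac{\mathrm dx_w}{x_w}$
with $g\in\mathcal O_{\mathcal Y,P}$. Then $g$ is an algebraic power series in
$x_0,\dots,x_w$, and $s^m\int_{T_P}\omega=(2\pi i)^w\Diag(g)(s)$. We conclude by
Lemma~\ref{lem:closure}(i).
\end{proof}

For the converse we use two standard facts on admissible variations of mixed
Hodge structure \cite{SZ85,Sai90}.

\begin{enumerate}[(H1)]
\item (Fixed part.) If $\GG$ and $\HH$ are admissible on $S$, then the space
$\Hom(\GG,\HH)$ of morphisms of local systems carries a mixed Hodge structure.
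The maps $\GG\otimes\Hom(\GG,\HH)\to\HH$ and
$\Hom(\GG,\HH)\to\Hom(\psi\GG,\psi\HH)$ respect the mixed Hodge structures.
\item (Nearby cycles.) Let $\pi\colon U\to\mathbb A^1$ be a morphism of
varieties, not necessarily proper. Then $R^n\pi_*\Q$ is admissible on a dense
open set. The base change map $\psi R^n\pi_*\Q\to H^n(U_0,R\Psi\Q)$ is a
morphism of mixed Hodge structures, and so is its composite with the restriction
to the Milnor fibre at any point of $U_0$.
\end{enumerate}

\begin{lem}\label{lem:minimal}
Let $\HH$ be admissible on $S$ and let $\tau\colon\psi\HH\to\Q(j)$ be a morphism
of mixed Hodge structures. Then $\tau$ factors through a quotient variation
$\HH'$ such that no non-zero local subsystem of $\HH'_\C$ is annihilated by
$\tau$.
\end{lem}

\begin{proof}
Choose $\HH'$ of minimal rank among the quotient variations through which $\tau$
factors. Suppose that $\tau$ annihilates an irreducible subsystem of $\HH'_\C$.
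This subsystem is a constituent of $\GG_\C$ for some $\GG=\gr^W_i\HH'$. As
$\GG_\C$ is semisimple, there is a non-zero flat map
$\phi\colon\GG_\C\to\HH'_\C$ with $\tau\phi=0$. By (H1), the map
$\phi\mapsto\tau\phi$ on $\Hom(\GG,\HH')$ is a morphism of mixed Hodge
structures, and we have just seen that its kernel $K$ is non-zero. The image of
$\GG\otimes K\to\HH'$ is then a non-zero subvariation annihilated by $\tau$.
This contradicts minimality.
\end{proof}

\begin{prop}\label{prop:converse}
Let $f\neq0$ be an extremal period of an isotypic effective variation $\VV$ of
weight $w$. If $f$ is a diagonal, then all but finitely many fibres of $\VV$ are
geometric.
\end{prop}

\begin{proof}
Write $f=\Diag(P/Q)$ in the variables $x_0,\dots,x_n$, with $Q(0)\ne0$. Let
$U=\{Q\ne0\}\subseteq\mathbb A^{n+1}$ and $\pi=x_0\cdots x_n$. After shrinking
$S$, the variation $\HH=R^n\pi_*\Q(n)$ is admissible on $S$. The Milnor fibre of
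$\pi$ at the origin retracts onto a compact $n$-torus, and its $H^n$ is
$\Q(-n)$. By (H2), integration over this torus is a morphism
$\tau\colon\psi\HH\to\Q(0)$. By Cauchy's formula, $f$ is the value of $\tau$ on
a constant multiple of
$\frac PQ\frac{\mathrm dx_1}{x_1}\wedge\dots\wedge\frac{\mathrm dx_n}{x_n}$.

Let $\HH'$ be the quotient given by Lemma~\ref{lem:minimal}. Put
$\mathcal D=\C(t)[\theta]$, and let $\mathcal V$ and $\mathcal H'$ be the
$\mathcal D$-modules of rational sections attached to $\VV$ and $\HH'$. Pairing
with $\tau$ maps $\mathcal H'$ to a space of functions. This map is
$\mathcal D$-linear, it is injective by the choice of $\HH'$, and its image
contains $\mathcal Df$.

Write $f=\fr{\gamma,\omega}$ with $\gamma$ in the image of $N^w$. Since
$\mathcal V$ is semisimple, there is a $\mathcal D$-linear projection $p$ of
$\mathcal V$ onto $\mathcal D\omega$. The composite
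\[
\mathcal V\xrightarrow{\ p\ }\mathcal D\omega\xrightarrow{\ \gamma\ }
\mathcal Df\hookrightarrow\mathcal H'
\]
defines a flat map $\phi\colon\VV_\C\to\HH'_\C$ with $\tau\phi=\gamma p$. The
functional $\gamma p$ is non-zero, because it takes the value $f$ on $\omega$.
It lies in the image of $N^w$, because $p$ commutes with $N$.

By (H1), the map $\rho\colon\Hom(\VV,\HH')\to(\psi\VV)^\vee$,
$\phi\mapsto\tau\phi$, is a morphism of mixed Hodge structures. It is injective
by the choice of $\HH'$. We have shown that its image meets $W_{-2w}$
non-trivially over $\C$, hence also over $\Q$. By \eqref{eq:top},
$\Hom(\VV,\HH')$ therefore contains a copy of $\Q(w)$. This is a non-zero
morphism of variations $\VV(w)\to\HH'$.

This morphism is injective on an irreducible summand $\VV'$ of $\VV$. Thus, for
$t\in S$, the Hodge structure $\VV'_t(w)$ is a subquotient of
$\gr^W_{2n-w}H^n(U_t)(n)$. Take a smooth projective compactification of $U_t$
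with simple normal crossings boundary, and let $Y$ be the disjoint union of its
closed strata of dimension $w$. Then $\gr^W_{2n-w}H^n(U_t)$ is a subquotient of
$H^w(Y)(w-n)$ \cite{Del71}. Hence $\VV'_t$ is geometric, and so is $\VV_t$,
which is a sum of copies of it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mum}]
Let $\WW$ be the isotypic component of the rational local system $R^k\pi_*\Q$
whose complexification contains $\LL$. It is a subvariation, and the irreducible
constituents of $\WW_\C$ are Galois conjugates of $\LL$. The Hodge structure
$K=N^w\psi\WW$ is pure of weight $k-w$, and it is motivic by Steenbrink's
spectral sequence. Applying $N^w$ and contracting gives a non-zero morphism
$\tau\colon\psi(\WW\otimes K^\vee)\to\Q(-w)$. Let $\VV$ be the quotient of
$\WW\otimes K^\vee$ provided by Lemma~\ref{lem:minimal}. It is a direct summand,
so it has weight $w$ and motivic fibres. Moreover $\VV_\C$ contains a copy of
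$\LL$.

By \cite[Prop.~1.13]{Del87}, $\VV_\C$ is a direct sum of irreducible local
systems which are complex subvariations. On each of them $\tau$ is non-zero, so
its limit contains a vector of type $(w,w)$ which is not killed by $N^w$. As the
rank is $w+1$, the types of the limit are $(p,p)$ with $0\le p\le w$. Thus $\VV$
is effective.

If a non-zero period $\fr{\gamma,\omega}$ of $\LL$ is a power series, then
$\gamma$ is invariant under local monodromy, since $\LL$ is irreducible. So
$\gamma$ lies in the kernel of $N$ on $\LL^\vee$, which is the image of $N^w$.
Theorem~\ref{thm:crit}(a) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:hyp}}\label{sec:hyp}

A non-reduced function is naturally a period of a mixed variation, to which
Conjecture~\ref{conj:E} does not apply. We will therefore write it as the
boundary value of a series in two variables which is a period of a pure
variation of larger weight.

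\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Algebraic series are diagonals, so let $F$ be transcendental. By
\eqref{eq:contr} and Lemma~\ref{lem:closure}(ii), $F$ is a diagonal if and only
if $F^\cc$ is. We may therefore assume that $F$ is contracted, with rational
parameters. Then $r\ge2$: for $r=0$ we have $F=1/(1-t)$, and for $r=1$ we have
$b_1\in\Z$, so that $F$ is algebraic. Since $h\ge1$, we may assume $b_1\in\Z$.

(a) Proposition~\ref{prop:hyp}(i) gives $\varphi\in\Q\ps{t,y}$ and a
transcendental $y_0$ such that $\varphi(t,y_0t)$ is an extremal period of an
effective variation with motivic fibres. Under Conjecture~\ref{conj:E} it is a
diagonal, by Theorem~\ref{thm:crit}(a). By Lemma~\ref{lem:closure}(iv), so is
$\varphi(t,0)$. This series differs from $t^{b_1-1}F$ by a polynomial, so $F$ is
a diagonal.

(b) Apply both parts of Theorem~\ref{thm:crit} to
Proposition~\ref{prop:hyp}(ii).
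\end{proof}

The first step is a twist by a Hodge structure of CM type, in the spirit of
\cite{vG01,Abd05}. If a number field $E$ acts on a variation $\WW$, then
$\WW_\C=\bigoplus_\sigma\WW_\sigma$, where $\sigma$ runs over the embeddings of
$E$ into $\C$. The \emph{width} of $\WW_\sigma$ is the difference between the
largest and the smallest $p$ with $\WW_\sigma^{p,q}\ne0$.

\begin{lem}\label{lem:twist}
Let $\WW$ be a variation on $S$ with motivic fibres and with an action of a CM
field $E$. Assume that $N^w\ne0$ and that every $\WW_\sigma$ has width at most
$w$. Then there is a Hodge structure $J$ of dimension one over $E$ such that
$\WW\otimes_EJ$ is effective of weight $w$ and has motivic fibres. Its local
system is isomorphic to that of $\WW$.
\end{lem}

\begin{proof}
Since $N$ is rational and $E$-linear, $N^w\ne0$ on every $\WW_\sigma$. Since $N$
has type $(-1,-1)$ on the limit, every width is exactly $w$. Let $k$ be the
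weight of $\WW$ and let $p_\sigma$ be the smallest Hodge index of $\WW_\sigma$.
Hodge symmetry gives $p_\sigma+p_{\bar\sigma}+w=k$. Let $J=E$, with $J_\sigma$ of
type $(-p_\sigma,-p_{\bar\sigma})$. Then $\WW\otimes_EJ$ is effective of weight
$w$.

The function $\sigma\mapsto p_\sigma$ has constant sum on conjugate pairs, so it
is an integral combination of characteristic functions of CM types. Thus $J$ is
a tensor product over $E$ of first cohomology groups of CM abelian varieties and
of their duals. A tensor product over $E$ is a direct summand of the tensor
product over $\Q$. Hence $\WW\otimes_EJ$ is polarizable and has motivic fibres.
\end{proof}

Next we construct $\WW$. A \emph{Gamma datum} is a finite family
$(\ell_i,c_i)_{i\in I}$, where the $\ell_i$ are integral linear forms on $\Z^k$
with sum zero and $c_i\in\Q$. Put $\Lambda=\Z^I/\ell(\Z^k)$, let
$\alpha_i\in\Lambda$ be the classes of the basis vectors, and let
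$\beta=\sum c_i\alpha_i$. We require that $\ell\colon\Z^k\to\Z^I$ be a split
injection, that the $\alpha_i$ be distinct, and that $\beta$ have order $D\ge3$
in $\Lambda_\Q/\Lambda$. There is a linear form $\deg$ on $\Lambda$ with
$\deg\alpha_i=1$ for all $i$.

The facets of the cone $C=\sum\R_{\ge0}\alpha_i$ correspond to the primitive
non-zero vectors $\nu\in\N^I$ of minimal support with $\sum\nu_i\ell_i=0$. We
call the datum \emph{non-resonant} if $\sum\nu_ic_i\notin\Z$ for all these
$\nu$, and also $\sum c_i\notin\Z$. The associated \emph{$A$-hypergeometric
system}, in variables $z=(z_i)_{i\in I}$, is
\begin{equation}\label{eq:gkz}
(\partial^{l_+}-\partial^{l_-})\Phi=0\quad\bigl(l\in\ell(\Z^k)\bigr),\qquad
\Bigl(\sum_i\alpha_iz_i\partial_i+\beta\Bigr)\Phi=0,
\end{equation}
where $l_\pm$ are the positive and negative parts of $l$. The torus
$T=\Hom(\Lambda,\C^*)$ acts on $(\C^*)^I$ through the characters $\alpha_i$.
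Finally, for $\lambda$ prime to $D$ put
\[
H_\lambda(s)=\sum_{i\in I}\fr{\lambda c_i+\ell_i(s)},
\]
defined for those $s\in\R^k$ for which no argument is an integer.

\begin{lem}\label{lem:toric}
For a non-resonant Gamma datum there are a $T$-stable dense open set
$\Omega\subseteq(\C^*)^I$ and a variation $\WW$ on $\Omega$ with geometric fibres
and an action of $\Q(\zeta_D)$, whose components $\WW_\lambda$,
$\lambda\in(\Z/D)^*$, have the following properties.
\begin{enumerate}[(i)]
\item $\WW_1$ is irreducible, and the local solutions of \eqref{eq:gkz} on
$\Omega$ are the periods of one algebraic section $\omega$ of its de Rham bundle.
\item $\WW_\lambda$ has width at most $\max H_\lambda-\min H_\lambda-k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa=|I|-k$ be the rank of $\Lambda$. Put $\Lambda'=\Lambda+\Z\beta$,
$T'=\Hom(\Lambda',\C^*)$ and $g=\sum z_ix^{\alpha_i}$. The Newton polytope of
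$1-g$ is $\Delta=\{u\in C:\deg u\le1\}$. Let $\Omega$ be the set of $z$ for
which $1-g$ is non-degenerate, and let $Y_z=\{g=1\}\subset T'$. The kernel of
$T'\to T$ is cyclic of order $D$ and acts on $Y_z$. Let $\WW_z$ be the part of
$H^{\kappa-1}(Y_z,\Q)$ on which it acts through faithful characters. These
characters are the classes of the $\lambda\beta$ in $\Lambda'/\Lambda$.

By Batyrev's theorem \cite[\S\S7--8]{Bat93}, the space $H^{\kappa-1}(Y_z,\C)$ is
spanned, modulo the cohomology of $T'$, by the residues of the forms
\[
\frac{x^u}{(1-g)^j}\,\frac{\mathrm dx}{x},\qquad j\ge1,\quad u\in j\Delta\cap\Lambda'.
\]
Those with $j\le j_0$ span $F^{\kappa-j_0}$, and those with $u$ in the interior
of $j\Delta$ span $W_{\kappa-1}$. The cyclic group acts trivially on the
cohomology of $T'$, and the component $\WW_\lambda$ corresponds to
$u\in\lambda\beta+\Lambda$. By non-resonance, no such $u$ lies on the boundary
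of any $j\Delta$. Hence $\WW_z$ is pure of weight $\kappa-1$. It is then a
quotient of the cohomology of a smooth compactification, so it is geometric.

(i) Let $\omega$ be the residue of $x^\beta(1-g)^{-1}\mathrm dx/x$. The variety
$Y_z$ is a cyclic \'etale cover of the complement of $\{g=0\}$ in $T/\C^*$. The
periods of $\omega$ are the Euler integrals of $x^\beta g^{-\deg\beta}$ over
twisted cycles in this complement. For non-resonant parameters, these integrals
identify the twisted homology with the solution sheaf of \eqref{eq:gkz}, and
this local system is irreducible \cite[Thms.~2.10 and 2.11]{GKZ90}.

(ii) Suppose $F^{\kappa-j}\WW_\lambda\ne0$. Then some
$u\in\lambda\beta+\Lambda$ in the interior of $C$ has $\deg u<j$. Write
$u=\sum y_i\alpha_i$ with all $y_i>0$. There is an $s\in\R^k$ with
$y_i\equiv\lambda c_i+\ell_i(s)\pmod\Z$ for all $i$. Adding a small vector of
$\ell(\R^k)$ to $y$ does not change $u$, so we may assume that no $y_i$ is an
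integer. Then $j>\sum y_i\ge H_\lambda(s)$. Hence every Hodge type $(p,q)$ of
$\WW_\lambda$ satisfies
\[
p\le\kappa-\lceil\min H_\lambda\rceil .
\]
Complex conjugation exchanges $\WW_\lambda$ and $\WW_{-\lambda}$, and
$H_{-\lambda}(-s)=|I|-H_\lambda(s)$. So we also have
$q\le\lfloor\max H_\lambda\rfloor-k$. As $p+q=\kappa-1$, the width is at most
$\lfloor\max H_\lambda\rfloor-\lceil\min H_\lambda\rceil+1-k$. All values of
$H_\lambda$ are congruent modulo $\Z$ to the non-integer $\lambda\sum c_i$, so
this is the stated bound.
\end{proof}

Now let $F$ be contracted and globally bounded, of height $h$, with $r\ge2$ and
$b_1\in\Z$. Let $D_0$ be the common denominator of its parameters. Choose
distinct odd primes $P,P'>D_0$ and a number $\delta\in\frac1{P'}\Z\setminus\Z$.
Put $h'=2r(P-1)$. Let $e_1,\dots,e_{h'+r-h}$ be a list of elements of
$\{\frac1P,\dots,\frac{P-1}P\}$ in which each element occurs at least $2r$
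times. We define one Gamma datum in the variable $n$ and one in the variables
$n,m$:
\begin{align*}
\mathcal G_1\colon\quad&(n,a_i),\qquad(-n,1-b_j),\qquad(0,\delta);\\
\mathcal G_2\colon\quad&(n,a_i),\qquad(-n,1-b_j)\ \text{ for }b_j\in\Z,\qquad
(-n-m,1-b_j)\ \text{ for }b_j\notin\Z,\\
&(m,e_l),\qquad h'\text{ copies of }(-m,0),\qquad(0,\delta).
\end{align*}
In both cases the forms add up to zero. The $\alpha_i$ are distinct, because
every non-zero vector of $\ell(\Z^k)$ has at least four non-zero entries. The
order $D$ of $\beta$ is the common denominator of the $c_i$, because $-n$ (and,
in $\mathcal G_2$, also $-m$) occurs with an integral constant.

\begin{lem}\label{lem:data}
The datum $\mathcal G_2$ is non-resonant and satisfies
$\max H_\lambda-\min H_\lambda\le h+h'$. If $F$ is reduced, then $\mathcal G_1$
is non-resonant and satisfies $\max H_\lambda-\min H_\lambda\le h$.
\end{lem}

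\begin{proof}
In both cases $P'$ divides the denominator of $\sum c_i$. For $\mathcal G_1$ the
sums $\sum\nu_ic_i$ are $\delta$ and the numbers $a_i+1-b_j$, and
$H_\lambda(-x)$ differs from \eqref{eq:Z1} by a constant. This proves the second
assertion.

For $\mathcal G_2$ the minimal relations are the zero form, $n+(-n)$, $m+(-m)$
and $n+m+(-n-m)$. Modulo $\Z$ the corresponding sums are $\delta$, $a_i$, $e_l$
and $a_i+e_l-b_j$, and none of them is an integer. For generic $x,y\in(0,1)$,
the function $H_\lambda(-x,-y)$ differs by a constant from
\[
Z_\lambda(x,y)=\#\{i:\fr{\lambda a_i}<x\}+\#\{l:\fr{\lambda e_l}<y\}
-\sum_{b_j\notin\Z}\bigl\lfloor x+y+1-\fr{\lambda b_j}\bigr\rfloor .
\]
We have
$Z_\lambda(x,y)+Z_{-\lambda}(1-x,1-y)=r+(h'+r-h)-2(r-h)=h+h'$. It is therefore
enough to show that $Z_\lambda\ge0$.

If $y>1/P$, then the second term is at least $2r$ and the sum is at most $2r$.
Suppose $y<1/P$, so that $y<1/D_0$. Then the sum counts the non-integral $b_j$
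with $\fr{\lambda b_j}<x+y$. If there are any, let $\xi$ be the largest of these
values $\fr{\lambda b_j}$. By \eqref{eq:christol}, the sum is at most the number
of $i$ with $\fr{\lambda a_i}<\xi$. Each such $i$ satisfies
$\fr{\lambda a_i}\le\xi-1/D_0<x$, so it is counted by the first term.
\end{proof}

\begin{prop}\label{prop:hyp}
\begin{enumerate}[(i)]
\item There are $\varphi\in\Q\ps{t,y}$ and a transcendental number $y_0$ such
that $\varphi(t,0)-t^{b_1-1}F(t)$ is a polynomial and $\varphi(t,y_0t)$ is a
non-zero extremal period of an effective variation with motivic fibres.
\item If $F$ is reduced, then $t^{b_1-1}F(t)$ is, up to adding a polynomial, an
extremal period of an isotypic effective variation $\VV_F$ of weight $h-1$ with
motivic fibres.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $\mathcal G_2$ consider the series
\[
\Phi=\sum_{(n,m)\in\Z^2}\ \prod_{i\in I}\frac{z_i^{v_i}}{\Gamma(1+v_i)},
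\qquad v_i=-c_i-\ell_i(n+\varepsilon_1,m+\varepsilon_2),
\]
with coefficients in
$\C[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^h,\varepsilon_2^{h'})$. It is a
formal solution of \eqref{eq:gkz}. The $h'$ factors
$1/\Gamma(1+m+\varepsilon_2)$ kill the terms with $m<0$. The $h$ factors
$1/\Gamma(b_j+n+\varepsilon_1)$ with $b_j\in\Z$ kill the terms with $n$
sufficiently negative. Since $\sum\ell_i=0$, Stirling's formula shows that the
remaining coefficients grow at most exponentially.

Set the variable belonging to $(-n,1-b_1)$ equal to $(-1)^rt$, set the variable
belonging to one copy of $(-m,0)$ equal to $y$, and set all others equal to $1$.
This slice meets each $T$-orbit in $(\C^*)^I$ exactly once, so $\Omega$ is dense
in it. Near the points of the slice with $t,y$ small, $\Phi$ converges. By
Lemma~\ref{lem:toric}(i), its coefficients in $\varepsilon$ are periods of
$\omega$.

On the slice, $\Phi$ is $t^{\varepsilon_1}y^{\varepsilon_2}$ times a Laurent
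series. Using $\Gamma(1-a)/\Gamma(1-a-n)=(-1)^n(a)_n$, we see that
$\Phi|_{\varepsilon=0}$ is a non-zero constant times a series
$\varphi\in\Q\ps{t,y}$ for which $\varphi(t,0)-t^{b_1-1}F(t)$ is a polynomial.

Choose a transcendental $y_0$ such that the line $y=y_0t$ meets $\Omega$, and
restrict $\WW$ to this line. Then $\varphi(t,y_0t)\ne0$. The monodromy around
$t=0$ multiplies $\Phi$ by $\exp(2\pi i(\varepsilon_1+\varepsilon_2))$. Put
$w=h+h'-2$. Since
\[
(\varepsilon_1+\varepsilon_2)^w=\binom w{h-1}\varepsilon_1^{h-1}\varepsilon_2^{h'-1},
\]
the operator $N^w$ sends the coefficient of
$\varepsilon_1^{h-1}\varepsilon_2^{h'-1}$ in $\Phi$ to a non-zero multiple of
$\varphi(t,y_0t)$. Thus $\varphi(t,y_0t)=\fr{N^w\gamma,\omega}$ for some
$\gamma$, and in particular $N^w\ne0$. By Lemmas~\ref{lem:toric}(ii) and
\ref{lem:data}, all widths are at most $w$. Lemma~\ref{lem:twist} gives the
required variation.

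(ii) Repeat the argument with $\mathcal G_1$ and the ring
$\C[\varepsilon_1]/(\varepsilon_1^h)$. Now $w=h-1$, and we define
$\VV_F=\WW\otimes_EJ$ on the $t$-line, with $E=\Q(\zeta_D)$. By the homogeneity
equations in \eqref{eq:gkz}, $\pi_1(T)$ acts on $\WW_1$ by scalars. So $\WW_1$
remains irreducible on the slice, and $\VV_F$ has no proper non-zero $E$-stable
subvariation. Isotypic components are $E$-stable, hence $\VV_F$ is isotypic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
By Theorem~\ref{thm:christol}, $\widetilde F$ is globally bounded. Choose $P'$
prime to $\lambda$, and use $\lambda\delta$ in the datum $\mathcal G_1$ of
$\widetilde F$. This replaces $\beta$ by an element of $\lambda\beta+\Lambda$.
The lattice $\Lambda'$ and the varieties $Y_z$ do not change, so
$\VV_{\widetilde F}=\VV_F$. Apply Theorem~\ref{thm:crit}.
\end{proof}

\section{Proof of Theorem~\ref{thm:X}}\label{sec:X}

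Let $M=n+2$ be the number of variables and put $c=\lceil M/d\rceil=j+1$ and
$w=M-2c=n-2j$. For a form $G$ of degree $d$, let $U(G)$ be the complement of
$\{G=0\}$ in $\PP^{M-1}$. If $G$ is non-singular, then by Griffiths' theorem
\cite{Gri69}
\begin{equation}\label{eq:V}
H^{M-1}(U(G),\Q)(c)\cong H^n_\prim(\{G=0\},\Q)(j)
\end{equation}
is effective of weight $w$.

Since $2c\le M\le cd$, we can divide the variables into blocks $I_1,\dots,I_c$
of sizes $M_b\in[2,d]$. For each block choose a monomial $x^{u_b}$ of degree $d$
which involves exactly the variables of $I_b$ and has at least one exponent
equal to $1$. Put $u=\sum u_b$, $G_0=\sum x^{u_b}$ and $G_1=\sum x_i^d$. Let
$\alpha$ run over the exponents of the monomials of degree $d$, and define
\begin{equation}\label{eq:Psi}
\Psi(a)=\sum_m\frac{k_1!\cdots k_c!}{\prod_\alpha m_\alpha!}\prod_\alpha(-a_\alpha)^{m_\alpha}.
\end{equation}
The sum is over all families $m_\alpha\in\N$ such that
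$\sum m_\alpha\alpha=\sum k_bu_b$ for some $k_1,\dots,k_c\in\N$.

Fix $K\geq 1$ larger than the order of vanishing at $t=0$ of the discriminant of
$G_0+tG_1$. We consider families of forms of degree $d$ of the shape
\begin{equation}\label{eq:curve}
G(t)=G_0+tG_1+t^KG_2(t)=G_0+\sum_\alpha a_\alpha(t)x^\alpha,\qquad G_2\in\Qb[t][x].
\end{equation}
Let $S$ be the set of $t\ne0$ for which $G(t)$ is non-singular, let $\VV$ be the
variation \eqref{eq:V} on $S$, and let $f(t)=\Psi(a(t))$. Note that $f(0)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:X}]
By Lemma~\ref{lem:curve}, we can choose \eqref{eq:curve} so that $G(1)$ defines
$X$ and $\VV$ is irreducible. By Proposition~\ref{prop:X}, $f$ is an extremal
period of $\VV$; in particular it is convergent and D-finite. The same applies
to its Galois conjugates.

Let $L$ be a number field containing the coefficients of $G(t)$. By
Lemma~\ref{lem:int}, $f(Ct)\in\mathcal O_L\ps t$ for some integer $C\ge1$. The
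coordinates of $f$ in a $\Z$-basis of $\mathcal O_L$ are linear combinations of
its conjugates, so they are globally bounded D-finite series in $\Q\ps t$. By
Conjecture~\ref{conj:C} they are diagonals, and hence so is $f$.
Theorem~\ref{thm:crit}(b) shows that the fibre $\VV_1=H^n_\prim(X,\Q)(j)$ is
geometric.

We obtain a surjection $H^w(Y,\Q)(-j)\to H^n_\prim(X,\Q)$ with $\dim Y=w$. Under
the Hodge conjecture it is induced by a cycle of dimension $n-j$ on $Y\times X$.
Its image is supported on the projection of that cycle to $X$.
\end{proof}

For $d\mid M$ the next lemma is due to Adolphson and Sperber \cite{AS19}. The
count in its proof is modelled on that of Ax \cite{Ax64}.

\begin{lem}\label{lem:int}
The coefficients of $\Psi$ are integers.
\end{lem}

\begin{proof}
Let $q$ be a prime power. For $i\in I_b$ write $u(i)\geq 1$ for the $i$-th entry
of $u$. The integer $\sum_\alpha\lfloor m_\alpha/q\rfloor\alpha_i$ is at most
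$k_bu(i)/q$, hence at most $u(i)\lfloor k_b/q\rfloor+u(i)-1$. Summing over all
$i$ gives
\[
d\sum_\alpha\lfloor m_\alpha/q\rfloor\le d\sum_b\lfloor k_b/q\rfloor+cd-M.
\]
As $cd-M<d$, we get $\sum\lfloor m_\alpha/q\rfloor\le\sum\lfloor k_b/q\rfloor$.
Legendre's formula finishes the proof.
\end{proof}

\begin{prop}\label{prop:X}
For every family \eqref{eq:curve}, $f$ is an extremal period of $\VV$.
\end{prop}

\begin{proof}
\emph{Step 1: $f$ is a period.} Let
$L_b=\{x\in\C^{I_b}:|x_i|=1\text{ for all }i,\ x^{u_b}=1\}$. This is a connected
compact torus of dimension $M_b-1$. Let $\Gamma_b=\R_{\ge0}L_b$ and
$\Gamma=\prod\Gamma_b$. Then $\Gamma$ is the cone over the join
$L=L_1*\dots*L_c$, and $G_0\ge\max|x_i|^d$ on $\Gamma$.

Replace a variable of exponent $1$ in $I_b$ by the coordinate $x^{u_b}$. One
finds, for $v\in\N^{I_b}$ and a suitable orientation,
\[
\int_{\Gamma_b}e^{-x^{u_b}}x^{v+u_b}\frac{\mathrm dx}x=
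\begin{cases}(2\pi i)^{M_b-1}k!&\text{if }v=ku_b\text{ with }k\in\N,\\
0&\text{otherwise.}\end{cases}
\]
Let $G=G_0+\sum a_\alpha x^\alpha$ with $\sum|a_\alpha|<1$. We expand the
exponential, which dominated convergence permits, and we also integrate along
the rays of $\Gamma$. This gives
\[
(2\pi i)^{M-c}\,\Psi(a)=\int_\Gamma e^{-G}x^u\frac{\mathrm dx}x
=\frac{(c-1)!}d\int_L\frac{x^u}{x_1\cdots x_M}\,\frac{\eta}{G^c},
\]
where $\eta$ is the contraction of $\mathrm dx_1\wedge\dots\wedge\mathrm dx_M$
with the Euler vector field. The last integrand is a regular form on $U(G)$. So
$f$ is the period of an algebraic form over the class
$[L]\in H_{M-1}(U(G(t)))$. It remains to show that $[L]$ is in the image of
$N^w$.

\emph{Step 2: reduction to $G_2=0$.} By the choice of $K$, the forms
$G_0+tG_1+\sigma t^KG_2(t)$ are non-singular for all $\sigma\in[0,1]$ and all $t$
in a small punctured disc. This homotopy identifies the two local systems on the
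disc and preserves $[L]$. We may thus assume that $G(t)=\sum_bG^{(b)}(t)$, where
$G^{(b)}(t)=x^{u_b}+t\sum_{i\in I_b}x_i^d$.

\emph{Step 3: one block.} The varieties $U(G^{(b)}(t))\subset\PP^{M_b-1}$ form a
smooth family whose fibre at $t=0$ is $(\C^*)^{M_b-1}$. The image of $L_b$ lies
in all fibres with $t$ small, including this one. By (H2), integration over
$L_b$ is a morphism of mixed Hodge structures
\[
\psi H^{M_b-1}\bigl(U(G^{(b)}(t))\bigr)(1)\longrightarrow
H^{M_b-1}\bigl((\C^*)^{M_b-1}\bigr)(1)=\Q(-w_b),\qquad w_b=M_b-2.
\]
The variation on the left is the primitive cohomology of a hypersurface of
dimension $w_b$, so it is effective of weight $w_b$. By \eqref{eq:top},
$[L_b]=N^{w_b}\delta_b$ for some class $\delta_b$, and $N^{w_b+1}\delta_b=0$.

\emph{Step 4: joining the blocks.} For a form $G$ let $A(G)=\{x:\re G(x)>0\}$.
The projection $A(G)\to U(G)$ is a fibre bundle whose fibre consists of $d$
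sectors, permuted by the $d$-th roots of unity. Hence $H_*(U(G),\Q)$ is the
$\mu_d$-invariant part of $H_*(A(G),\Q)$. The class of $L_b$ is invariant,
because $\mu_d$ acts on the connected group $L_b$ by translations.

The join of the sets $A(G^{(b)}(t))$ maps to $A(G(t))$. This yields a morphism
of local systems
\[
\bigotimes_bH_{M_b-1}\bigl(U(G^{(b)}(t))\bigr)\longrightarrow H_{M-1}\bigl(U(G(t))\bigr)
\]
which sends $\bigotimes[L_b]$ to $\pm[L]$. Since $\sum w_b=w$, Step~3 gives
\[
N^w\Bigl(\bigotimes_b\delta_b\Bigr)=\frac{w!}{w_1!\cdots w_c!}\bigotimes_b[L_b].
\]
So $[L]$ lies in the image of $N^w$.
\end{proof}

\begin{lem}\label{lem:curve}
There is a family \eqref{eq:curve} such that $G(1)$ defines $X$ and $\VV$ is
irreducible.
\end{lem}

\begin{proof}
Let $G_X$ be an equation of $X$. Let $\mathcal A$ be the space of forms of degree
$d$, and $\mathcal A^{\rm sm}$ the open set of non-singular forms. For
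$B\in\mathcal A$ put
\[
G_B(t)=G_0+tG_1+t^K\bigl(G_X-G_0-G_1+(t-1)B\bigr).
\]
Let $\mathcal U$ be the set of pairs $(B,t)$ with $t\ne0$ and
$G_B(t)\in\mathcal A^{\rm sm}$. The evaluation map
$\mathcal U\to\mathcal A^{\rm sm}$ has a section, given by $t=2$. It is therefore
surjective on fundamental groups, and remains so on every dense Zariski open
subset of $\mathcal U$.

Over a dense open subset of $\mathcal A$, the projection $(B,t)\mapsto B$ is a
topological fibre bundle with connected fibres and with the section $t=1$. The
fundamental group of its total space is generated by those of a fibre and of the
section. The evaluation map is constant on the section. Hence, for a general $B$
with coefficients in $\Qb$, the map $\pi_1(S)\to\pi_1(\mathcal A^{\rm sm})$ is
surjective. By Picard--Lefschetz theory, $\pi_1(\mathcal A^{\rm sm})$ acts
irreducibly on the primitive cohomology \cite[\S3.2]{Voi03}.
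\end{proof}

\section{Examples}\label{sec:ex}

\begin{ex}\label{ex:first}
Consider the function \eqref{eq:intro}, which is reduced of height $3$.
Condition \eqref{eq:christol} requires that at least one $\fr{\lambda a_i}$ be
smaller than $\frac12$. For $\lambda\equiv1,\dots,10\pmod{11}$, the number of
such $i$ is
\[
3,\ 3,\ 1,\ 2,\ 3,\ 1,\ 2,\ 3,\ 1,\ 1 .
\]
So the function is globally bounded. By Fedorov's formula \cite{Fed18}, the
counts $1,2,3$ correspond to components with Hodge numbers $(2,1,1)$, $(1,2,1)$
and $(1,1,2)$, up to reversing the order. The Hodge numbers of $\VV_F$ are thus
proportional to $(14,12,14)$. By Theorem~\ref{thm:hyp}(b), \eqref{eq:intro} is a
diagonal exactly if the fibres of $\VV_F$ occur in the second cohomology of
surfaces. A proof that it is not a diagonal would disprove the generalized Hodge
conjecture.
\end{ex}

\begin{ex}
The same counts show that
\[
\sum_{n\ge0}\frac{(\frac1{11})_n(\frac2{11})_n(\frac3{11})_n(\frac7{11})_n}{n!^4}\,
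\frac{t^n}{2n+1}
={}_5F_4\bigl([\tfrac1{11},\tfrac2{11},\tfrac3{11},\tfrac7{11},\tfrac12],
[\tfrac32,1,1,1];t\bigr)
\]
is globally bounded. It is contracted but not reduced, and the pair
$(\frac12,\frac32)$ makes $\mathcal G_1$ resonant. In $\mathcal G_2$ the factor
$(\frac32)_n$ is replaced by $(\frac32)_{n+m}$, which removes the resonance. This
is how Theorem~\ref{thm:hyp}(a) reaches the function.
\end{ex}

\begin{ex}
Let $d<M\le2d$, so that $c=2$ and the coefficients of \eqref{eq:Psi} are
$k_1!\,k_2!/\prod m_\alpha!$. The hypersurfaces are Fano, and their primitive
cohomology is known to be supported on a divisor (see \cite{Voi10}). By
Proposition~\ref{prop:X} and Theorem~\ref{thm:crit}(a), $\Psi(a(t))$ is
unconditionally a diagonal for every family \eqref{eq:curve}.

For $M=2d+1$ a third factorial appears in the numerator, and the coefficients are
still integers by Lemma~\ref{lem:int}. Christol's conjecture for these explicit
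series alone would show that $H^{2d-1}_\prim(X,\Q)(2)$ is geometric for every
smooth hypersurface $X\subset\PP^{2d}$ of degree $d$ over $\Qb$. This is the
range studied in \cite{Voi10}.
\end{ex}

\end{document}
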